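\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hs}{\mathcal{H}^s}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\swapnumbers \theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\title{Lipschitz equivalence of nonlinear self-conformal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A80; Secondary 37F10, 30F40}
\keywords{Bilipschitz maps, self-conformal sets, rigidity, Schottky groups, Julia sets}

\begin{document}
\begin{abstract}
We prove that two conformal Cantor sets of the same dimension, not both linear, are Lipschitz equivalent if and only if they have conformally equivalent open pieces. It is even enough that a Lipschitz image of one of them has positive measure in the other. This gives the bilipschitz classification of the limit sets of Schottky groups and of the totally disconnected quadratic Julia sets.
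\end{abstract}

\maketitle

\section{Introduction}

When is there a bilipschitz map of one self-conformal Cantor set $E$ onto another one $F$? It suffices that a conformal map carries a relatively open piece of $F$ onto a relatively open piece of $E$. For self-similar sets this is far from necessary, since their Lipschitz class does not depend on where the pieces are placed. We shall prove that for nonlinear sets it is necessary.

More exactly, let $E$ and $F$ have the same Hausdorff dimension $s$ and be generated by strongly separated, possibly graph directed, systems of real analytic conformal maps. Analyticity is a restriction only on the line. Suppose that one of the systems is nonlinear, which means that the logarithm of its derivative is not cohomologous to a locally constant function. Our main result, Theorem \ref{main}, says that four properties are then equivalent: some Lipschitz image of a subset of $E$ has positive $s$-dimensional measure in $F$; the two sets have Lipschitz equivalent subsets of positive measure; they are Lipschitz equivalent; they have conformally equivalent open pieces. The Lipschitz maps are not assumed to respect the generating maps, or any ordering.

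We give two applications. The limit sets of two Schottky groups are Lipschitz equivalent exactly when the groups are commensurable up to conjugation (Theorem \ref{schottky}). If $c$ and $\hat c$ lie outside the Mandelbrot set, the Julia sets of $z^2+c$ and $z^2+\hat c$ are Lipschitz equivalent exactly when $\hat c$ is $c$ or its complex conjugate (Theorem \ref{julia}). For small parameters the situation is the opposite: the Julia sets are then quasicircles, and by a theorem of Falconer and Marsh \cite{FM1} the dimension alone classifies them.

Our starting point is the paper \cite{LM} of Llorente and Mattila. They showed that strongly separated self-conformal sets with Lipschitz equivalent subsets of positive measure are Lipschitz equivalent, provided one of the systems has two maps; see \cite{DWXX} for general self-similar sets. This leaves open which sets actually are equivalent. That problem has been studied mainly for self-similar sets, where the known answers are algebraic conditions on the ratios; see \cite{CP}, \cite{FM2}, \cite{RRW}, \cite{RZ} and \cite{XX}. Balka and Keleti \cite{BK} asked whether a Lipschitz surjection between strongly separated self-similar sets of equal dimension forces Lipschitz equivalence. Counterexamples are due to Ruan and Xiao and to G\'asp\'ar, see \cite{G}. By our theorem there are no nonlinear ones. The rigidity theorems for nonlinear Cantor sets that we know of start either from a map which conjugates the dynamics, as in \cite{S1}, \cite{MPU} and \cite{COZ}, or from a map which is already holomorphic or $C^1$, as in \cite{DFG} and \cite{JX}. Here neither is available.

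The proof has three steps. First we replace the given map by maps which preserve Hausdorff measure, up to a factor, between Sullivan's limit geometries \cite{S2}, \cite{BF}. This principle goes back to Cooper and Pignataro \cite{CP}, and our version is close to arguments in \cite{DS} and \cite{G}. The second step is the main one. An entropy estimate finds many such maps which agree combinatorially to a great depth but belong to slightly different geometries. Subtracting their measure identities and rescaling produces an analytic map. We borrow here Furstenberg's Markov chains of magnifications \cite{F}, and the rescaling of small differences is in the spirit of \cite{BQ}. In the last step we show that the analytic map is conformal.

\section{Preliminaries}

We write $d(A)$ for the diameter of $A$ and $\Hs$ for $s$-dimensional Hausdorff measure. The notation $a\lesssim b$ means $a\leq Cb$ with $C$ independent of the paths, points and maps being varied, and $a\approx b$ means $a\lesssim b\lesssim a$. A map $f$ between open subsets of $\R^n$ is \emph{conformal} if it is real analytic and each $Df(x)$ is an orthogonal map multiplied by a number $|f'(x)|>0$.

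Take a finite directed graph with at least two edges in which, for some $N$, any two vertices are joined by a path of length $N$. A path $w$ has initial vertex $o(w)$, terminal vertex $t(w)$ and length $|w|$. Vertices count as paths of length $0$. Suppose that to the vertices $v$ correspond disjoint non-empty compact sets $E_v\subset\R^n$. Suppose that to each edge $e$ corresponds an injective conformal map $f_e$, defined near $E_{t(e)}$ and a contraction on $E_{t(e)}$, such that
$$E_v=\bigcup_{o(e)=v}f_e(E_{t(e)})\quad\text{and this union is disjoint.}$$
We then call $E=\bigcup_vE_v$ a \emph{conformal Cantor set}. With one vertex this is a self-conformal set satisfying the strong separation condition. For $w=e_1\dots e_j$ put
$$f_w=f_{e_1}\circ\dots\circ f_{e_j},\qquad E_w=f_w(E_{t(w)}),\qquad d_w=d(E_w).$$
The set $E_w$ is a \emph{cylinder} of level $j$. Every non-empty relatively open subset of $E$ contains arbitrarily many disjoint cylinders with prescribed terminal vertices.

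We say that $E$ is \emph{linear} if there is a continuous $u:E\to\R$ such that
$$\log|f_e'|+u\circ f_e-u\quad\text{is locally constant on }E_{t(e)}\text{ for every }e.$$
Otherwise $E$ is \emph{nonlinear}.

Since $E$ may lie on a curve or a sphere, we need the following lemma.

\begin{lemma}\label{unique}
The least dimension of a real analytic submanifold of $\R^n$ containing a neighbourhood of $x$ in $E$ is the same for all $x\in E$. Let $M$ be a connected analytic submanifold of this dimension. If an analytic function on $M$ vanishes on a non-empty relatively open subset $A$ of $E$ with $A\subset M$, then it vanishes on $M$.
\end{lemma}

\begin{proof}
The set where this dimension is smallest is open in $E$. Every point has a neighbourhood in $E$ which some $f_w$ maps onto an open part of that set. This gives the first claim. If the second one failed, then in local coordinates some partial derivative of the function, possibly of order zero, would vanish on an open part of $A$ while its gradient would not. Near a point of $A$ its zero set would be a manifold of smaller dimension containing a neighbourhood in $E$.
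\end{proof}

Fix $\lambda<1$ and a small $r>0$ with the following property. On the complex ball of radius $2r$ about any point of $E_{t(e)}$, both $f_e$ and $\log|f_e'|$ have bounded holomorphic extensions, $f_e$ is bilipschitz and $\|Df_e\|\leq\lambda$. We may take the cylinders of a high level as the new sets $E_v$, with restrictions of the old maps as the new ones. This does not affect linearity. So we shall always assume that $d(E_v)<(1-\lambda)r$ and that $E_v$ lies in a connected manifold $M_v$ as in Lemma \ref{unique} with $d(M_v)<r$.

Choose $x_v\in E_v$, let $U_v\subset\C^n$ be the open ball of radius $r$ about $x_v$, and let $V_v=U_v\cap\R^n$. Then $M_v\subset V_v$, and $f_e(U_{t(e)})$ is relatively compact in $U_{o(e)}$. By Lemma \ref{unique}, $f_w$ maps a neighbourhood of $E_{t(w)}$ in $M_{t(w)}$ into $M_{o(w)}$.

Let $s$ be the Hausdorff dimension of $E$. We use the standard consequences of bounded distortion, see \cite{B} and \cite{MU}. We have $\|Df_w\|\lesssim d_w$ on $U_{t(w)}$, and there are $\beta,\gamma\in(0,1)$ such that for $x,y\in V_{t(w)}$ and $A\subset E$,
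\begin{gather}
|f_w'(x)|\approx d_w,\quad |f_w(x)-f_w(y)|\approx d_w|x-y|,\quad\|D^2f_w(x)\|\lesssim d_w,\label{dist}\\
d_{ww'}\approx d_wd_{w'},\qquad\beta^{|w|}\lesssim d_w\lesssim\lambda^{|w|},\label{mult}\\
\dist(E_{we},E\setminus E_{we})\geq\gamma d_w,\label{gap}\\
\Hs(E_w)\approx d_w^s,\qquad\Hs(A)\lesssim d(A)^s.\label{reg}
\end{gather}

The letters $\theta$ and $\vartheta$ denote left-infinite paths. These form a compact space in the product topology. Let $\theta|j$ consist of the last $j$ edges of $\theta$, and put $E(\theta)=E_{t(\theta)}$. If $t(\theta)=v$, the \emph{limit chart} of $\theta$ is
\begin{equation}\label{chart}
\kappa_\theta=\lim_{j\to\infty}Df_{\theta|j}(x_v)^{-1}\bigl(f_{\theta|j}-f_{\theta|j}(x_v)\bigr).
\end{equation}
Consecutive terms differ by $O(d_{\theta|j})$ on $U_v$, so the convergence is uniform, also in $\theta$. On $V_v$ the charts are conformal and uniformly bilipschitz. In the same way the functions
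$$u_\theta=\log|\kappa_\theta'|=\lim_{j\to\infty}\bigl(\log|f_{\theta|j}'|-\log|f_{\theta|j}'(x_v)|\bigr)$$
extend to uniformly bounded holomorphic functions on $U_v$, which vanish at $x_v$ and depend continuously on $\theta$. If $t(\theta)=t(\vartheta)=o(w)$, the definitions give
\begin{gather}
\kappa_\theta\circ f_w=S\circ\kappa_{\theta w}\quad\text{with a similarity $S$ of ratio}\approx d_w,\label{sim}\\
u_{\theta w}-u_{\vartheta w}=(u_\theta-u_\vartheta)\circ f_w+\text{constant}.\label{diff}
\end{gather}
For $A\subset E(\theta)$ we put $\mu_\theta(A)=\Hs(\kappa_\theta(A))$. Thus $d\mu_\theta=e^{su_\theta}d\Hs$.

The next lemma is known for self-similar sets, see \cite{CP} and \cite{DWXX}.

\begin{lemma}\label{clopen}
Any two non-empty clopen subsets $A$ and $B$ of $E$ are Lipschitz equivalent.
\end{lemma}

\begin{proof}
Let $\sqcup$ denote a disjoint union at positive distance. By symmetry it is enough to show that $A\sqcup B$ is equivalent to $A$. As $A$ is a finite union of cylinders, we may take $A=E_v$. Choose a loop $w$ at $v$ and a clopen bilipschitz copy $B'$ of $B$ in $E_v\setminus E_w$. The sets $f_w^j(B')$, $j\geq0$, are disjoint. The $j$th one lies in $E_{w^j}$, at distance $\gtrsim d_{w^j}$ from the rest of $E$. Hence the map which equals $f_w$ on their union and the identity elsewhere is a bilipschitz map of $E_v$ onto $E_v\setminus B'$.
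\end{proof}

Throughout, $F\subset\R^p$ is a second conformal Cantor set of the same dimension $s$. Its finite paths are denoted by $\omega$, its left-infinite paths by $\eta$, its maps by $g_\omega$ and its measures by $\nu_\eta$. Its other objects carry a hat: $\hat d_\omega$, $\hat\kappa_\eta$, $\hat u_\eta$ and so on. The same $\lambda$, $\beta$ and $\gamma$ serve for both sets.

\section{Nonlinearity condition}

In this section we show that for a nonlinear set the differences $u_\theta-u_\vartheta$ detect every tangent direction. This is a form of Dolgopyat's non-integrability condition \cite{D}. We write $du_\theta$ for the differential of $u_\theta|M_v$, regarded as a field of covectors over $E_v$.

\begin{lemma}\label{linear}
The following are equivalent:
\begin{itemize}
\item[(a)] $E$ is linear;
\item[(b)] $u_\theta=u_\vartheta$ on $M_v$ whenever $t(\theta)=t(\vartheta)=v$;
\item[(c)] there are only finitely many different fields $du_\theta$.
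\end{itemize}
\end{lemma}

\begin{proof}
Assume (a), and let $x,y\in E_v$ lie in one cylinder of a sufficiently high level. Summing the defining relation along $\theta|j$ and letting $j\to\infty$, we get $u_\theta(x)-u_\theta(y)=u(x)-u(y)$. So $u_\theta-u_\vartheta$ is constant on a cylinder. By Lemma \ref{unique} it is constant on $M_v$, and it vanishes at $x_v$. This is (b).

Clearly (b) implies (c). It also implies (a): take $u=u_\theta$ on $E(\theta)$ and use \eqref{sim}.

Assume (c). By continuity there is $j$ such that $du_\theta$ depends only on $\theta|j$. Applying \eqref{diff} to all $w$ of length $j$ starting at $v$, we see that $du_\theta=du_\vartheta$ on $E_v$. Lemma \ref{unique}, applied to partial derivatives, gives (b).
\end{proof}

\begin{lemma}\label{split}
Let $E$ be nonlinear. Let $\cV$ be an analytic subbundle of $TM_v$ over a neighbourhood of a cylinder $E_{w_0}\subset E_v$, with $0<\operatorname{rank}\cV<\dim M_v$. Then the pull-backs $f_w^*\cV$, where $w$ begins with $w_0$, have infinitely many different germs along the sets $E_{t(w)}$.
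\end{lemma}

\begin{proof}
Let $\nabla$ be the Levi-Civita connection of $M_v$, and let $X_1,\dots,X_k$ be a local orthonormal frame of $\cV$. Put
$$\alpha_{\cV}(Y)=\frac1k\sum_{i=1}^k\langle\nabla_{X_i}X_i,Y\rangle\quad\text{for }Y\in\cV^\perp.$$
This does not depend on the frame. For $Y\in\cV$ use the same formula with a frame of $\cV^\perp$. We obtain a $1$-form $\alpha_{\cV}$. If the metric is multiplied by $e^{2u}$, then $\nabla_XX$ changes by $2du(X)X-|X|^2\operatorname{grad}u$, and so $\alpha_{\cV}$ becomes $\alpha_{\cV}-du$. Consequently
$$\alpha_{f_w^*\cV}=f_w^*\alpha_{\cV}+d\log|f_w'|.$$
Given $\theta$, let $w$ begin with $w_0$ and end with $\theta|j$. As $j\to\infty$, the right side tends to $du_\theta$ on $E(\theta)$. So finitely many germs would give finitely many $du_\theta$, contrary to Lemma \ref{linear}.
\end{proof}

\begin{lemma}\label{span}
Let $E$ be nonlinear. There is an integer $\ell\geq1$ with the following property. Let $v$ be a vertex, and for each path $b$ of length $\ell$ with $t(b)=v$ let $\vartheta_b$ be any left-infinite path ending with $b$. Then
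$$\max_{b,b'}|d(u_{\vartheta_b}-u_{\vartheta_{b'}})(x)\xi|\gtrsim|\xi|\quad\text{for }x\in E_v,\ \xi\in T_xM_v.$$
\end{lemma}

\begin{proof}
For $x\in M_v$ let $W_x\subset T_xM_v$ be the span of the gradients along $M_v$ of all $u_\theta-u_\vartheta$ with $t(\theta)=t(\vartheta)=v$. By \eqref{diff} and conformality, $f_w^*W\subset W$ near $E_{t(w)}$. Let $k$ be the largest value of $\dim W_x$ on $E$. It is positive by Lemma \ref{linear}. It is attained on a relatively open set, hence on cylinders with any terminal vertex, hence on all of $E$.

The wedge product of any $k+1$ of the gradients vanishes on $E_v$, and so on $M_v$ by Lemma \ref{unique}. Thus near each $E_v$ the spaces $W_x$ form an analytic bundle of rank $k$, and $f_w^*W=W$. Lemma \ref{split} forces $k=\dim M_v$.

By compactness, $\sup_{\theta,\vartheta}|d(u_\theta-u_\vartheta)(x)\xi|\gtrsim|\xi|$. If $\ell$ is large, changing $\theta$ and $\vartheta$ before their last $\ell$ edges changes the differentials by less than half of this lower bound.
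\end{proof}

\section{Extremal maps}\label{sec:ext}

In this section and the next we assume that
\begin{equation}\label{hyp}
\Hs(h(E'))>0\ \text{for some $E'\subset E$ and some Lipschitz map $h:E'\to F$.}
\end{equation}
We may take $E'$ closed. Sending every maximal cylinder disjoint from $E'$ to a nearest point of $E'$ defines a retraction of $E$ onto $E'$, which is Lipschitz by \eqref{gap}. So we may take $E'=E$.

By a \emph{triple} we mean $z=(\theta,\eta,h)$, where $h:E(\theta)\to F(\eta)$ is Lipschitz and not constant. Its \emph{image} is $Z=Z(z)=h(E(\theta))$. Triples converge if the paths converge and the maps converge uniformly. Let $L(z)$ be the Lipschitz constant of $\hat\kappa_\eta\circ h\circ\kappa_\theta^{-1}$, and put
$$R(z)=\frac{\nu_\eta(Z)}{L(z)^s\mu_\theta(E(\theta))},\qquad R=\sup_zR(z).$$
Then $R\leq1$. Restricting the map in \eqref{hyp} to a suitable small cylinder, we see that $R>0$. We call $z$ \emph{extremal} if $R(z)=R$.

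The \emph{restrictions} of $z$ are the triples $(\theta w,\eta,h\circ f_w)$. If $Z\subset F_\omega$, then $(\theta,\eta\omega,g_\omega^{-1}\circ h)$ is a \emph{magnification} of $z$. By \eqref{sim}, magnification does not change $R(z)$.

\begin{lemma}\label{extremal}
Extremal triples exist. For every $c>0$ those with $d(Z)\geq c$ form a compact set, on which $\nu_\eta(Z)$ is continuous. If $z=(\theta,\eta,h)$ is extremal, then so are its restrictions, and
\begin{gather}
L(z)\approx d(Z),\qquad\nu_\eta(Z)\approx d(Z)^s,\qquad d(h(E_w))\approx d_wd(Z),\label{size}\\
\nu_\eta(h(A))=RL(z)^s\mu_\theta(A)\quad\text{for all compact }A\subset E(\theta).\label{measure}
\end{gather}
Moreover, the images of disjoint cylinders meet in null sets.
\end{lemma}

\begin{proof}
If $R(z)\geq R/2$, then by \eqref{reg}
$$L(z)^s\lesssim\nu_\eta(Z)\lesssim d(Z)^s\lesssim L(z)^s.$$
In particular these maps are uniformly Lipschitz. If we magnify with the longest possible $\omega$, then \eqref{gap} gives $d(Z)\gtrsim1$. The function $L(z)$ is lower semicontinuous and $\nu_\eta(Z)$ is upper semicontinuous. So the Arzel\`a--Ascoli theorem gives both the existence and the compactness. On extremal triples $\nu_\eta(Z)=RL(z)^s\mu_\theta(E(\theta))$ is also lower semicontinuous.

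Let $z$ be extremal, and let $L_w$ be the Lipschitz constant of $\hat\kappa_\eta\circ h\circ\kappa_\theta^{-1}$ on $\kappa_\theta(E_w)$. By \eqref{sim} and the definition of $R$,
$$\nu_\eta(h(E_w))\leq RL_w^s\mu_\theta(E_w)\leq RL(z)^s\mu_\theta(E_w).$$
Add these inequalities over the cylinders of one level in $E(\theta)$. The right sides add up to $\nu_\eta(Z)$ and the left sides to at least that. So equality holds throughout, and the images overlap in null sets. This proves that the restrictions are extremal and that $L_w=L(z)$, which gives the last part of \eqref{size}. It also gives \eqref{measure} for clopen sets, and then for compact sets by taking decreasing intersections.
\end{proof}

For an extremal triple $z=(\theta,\eta,h)$ and a path $w$ starting at $t(\theta)$, let $\omega=\omega(z,w)$ be the longest path with $h(E_w)\subset F_\omega$. Put
$$z\cdot w=(\theta w,\eta\omega,g_\omega^{-1}\circ h\circ f_w).$$
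This triple is extremal. Its image has diameter $\gtrsim1$, since $d(h(E_w))\geq\gamma\hat d_\omega$. We have $(z\cdot w)\cdot w'=z\cdot ww'$. For fixed $w$ the path $\omega(z,w)$ is locally constant in $z$, so $z\mapsto z\cdot w$ is continuous.

\begin{thm}\label{family}
There are an integer $m_0$ and a non-empty compact set $\cZ$ of extremal triples, invariant under all the maps $z\mapsto z\cdot w$, such that the image of every $z\in\cZ$ contains a cylinder of level $m_0$.
\end{thm}

\begin{proof}
A \emph{packing} over $\eta$ is a finite family of extremal triples with second coordinate $\eta$ whose images meet pairwise in null sets. Its \emph{size} is the least diameter of these images. It is a \emph{tiling} if they cover $F(\eta)$.

Take a packing over $\eta$, and a path $\omega$ starting at $t(\eta)$ so long that $\gamma\hat d_\omega$ is smaller than the size. Split the domain of each member into the maximal cylinders $E_w$ with $d(h(E_w))<\gamma\hat d_\omega$. By \eqref{size} these diameters are $\approx\hat d_\omega$. By \eqref{gap} each $h(E_w)$ is contained in $F_\omega$ or disjoint from it. Take the restrictions of the first kind and magnify them by $\omega$. This gives the \emph{induced packing} over $\eta\omega$. Its size is at least a fixed $c_0>0$, and its images cover the preimage under $g_\omega$ of what was covered before.

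By \eqref{size} a packing of size at least $c_0$ has boundedly many members. The sum of the measures of the images is continuous, and the measure of their union is upper semicontinuous. Hence the packings of size at least $c_0$ form a compact set, and so do the tilings among them.

Start with a single extremal triple. By the density theorem there are arbitrarily long $\omega$ for which $\Hs(F_\omega\setminus Z)/\Hs(F_\omega)$ is arbitrarily small. A limit of the induced packings covers a closed set of full measure. So tilings exist.

In a tiling each image has positive measure. It therefore contains a cylinder which is disjoint from the other images. The same cylinder works for all nearby tilings. By compactness there is $m_0$ such that every image in a tiling of size at least $c_0$ contains a cylinder of level $m_0$.

Now let $z=(\theta,\eta,h)$ be a member of a tiling, let $w$ be long, and induce with $\omega=\omega(z,w)$. Since $d(h(E_w))\geq\gamma\hat d_\omega$, the cylinder $E_w$ is a union of cylinders of the splitting. Hence $Z(z\cdot w)$ contains an image from the induced tiling, and so a cylinder of level $m_0$. Let $\cZ$ be the closure of the set of all $z\cdot w$ with $w$ sufficiently long.
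\end{proof}

For $z\in\cZ$ we have $\hat d_{\omega(z,w)}\approx d_w$. From now on we take the paths of a large fixed length as the edges of the graph of $E$. This changes neither the limit charts nor, by Lemma \ref{linear}, linearity. We then have
\begin{equation}\label{step}
1\leq|\omega(z,e)|\lesssim1\quad\text{for all $z\in\cZ$ and all edges $e$ starting at $t(\theta)$.}
\end{equation}

\section{Analytic maps}

Let $m\geq m_0$. An \emph{$m$-type} $\tau$ consists of vertices $v$ and $\hat v$, a cylinder $B\subset F_{\hat v}$ of level $m_0$, and a set $D_A\subset E_v$ for each cylinder $A\subset B$ of level $m$. A triple $z=(\theta,\eta,h)\in\cZ$ has type $\tau$ if
$$t(\theta)=v,\quad t(\eta)=\hat v,\quad B\subset Z(z),\quad h^{-1}(A)=D_A\ \text{for all such }A.$$
Let $X_\tau$ be the set of pairs $(\theta,\eta)$ coming from such triples. It is compact. Every $z\in\cZ$ has some $m$-type. Only finitely many $m$-types occur, because the maps in $\cZ$ are uniformly Lipschitz.

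Let $(\theta,\eta),(\theta',\eta')\in X_\tau$ and put
\begin{equation}\label{phipsi}
\varphi=u_{\theta'}-u_\theta,\qquad\psi=\hat u_{\eta'}-\hat u_\eta.
\end{equation}
By \eqref{measure}, the ratios $\nu_{\eta'}(A)/\nu_\eta(A)$ and $\mu_{\theta'}(D_A)/\mu_\theta(D_A)$ differ by a factor independent of $A$. They are averages of $e^{s\psi}$ over $A$ and of $e^{s\varphi}$ over $D_A$. So there is a number $a$ such that
\begin{equation}\label{meet}
\text{the convex hulls of $\psi(A)$ and $a+\varphi(D_A)$ meet for every $A$.}
\end{equation}
Writing $\osc_A\psi=d(\psi(A))$, we conclude that
\begin{equation}\label{osc}
\osc_B\psi\leq\osc_{E_v}\varphi+2\max_A\osc_A\psi.
\end{equation}

\begin{lemma}\label{FE}
If $F$ is nonlinear, then so is $E$.
\end{lemma}

\begin{proof}
Fix $m$. For each $m$-type $\tau$ let $Y_\tau$ be the projection of $X_\tau$ to the second coordinate. We first show that some $Y_\tau$ has interior points.

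Fix $z\in\cZ$ with map $h$, and let $\eta$ and $j$ be arbitrary. As $Z(z)$ contains a cylinder, it contains a point $h(x)$ whose address contains $\eta|j$. Let $w$ run through the initial parts of the address of $x$. By \eqref{step}, the second coordinate of some $z\cdot w$ ends with $(\eta|j)\omega$, where $|\omega|\lesssim1$. Letting $j\to\infty$, we find $\tau$ and such an $\omega$ with $\eta\omega\in Y_\tau$. So finitely many closed sets $\{\eta:\eta\omega\in Y_\tau\}$ cover the space of left-infinite paths, and one of them has interior points.

Thus some $Y_\tau$ contains all left-infinite paths ending with a certain $\omega$, which we may take as long as we like. Let $B$ be the cylinder of $\tau$, and take $y,y'\in B$ with $|y-y'|=d(B)\approx1$. The vector $g_\omega(y')-g_\omega(y)$ has length $\approx\hat d_\omega$. Up to an error $O(\hat d_\omega^2)$ it is tangent to $\hat M_{o(\omega)}$ at $g_\omega(y)$. By Lemma \ref{span} for $F$ and \eqref{diff}, there are $\eta,\eta'$ such that $\psi=\hat u_{\eta'\omega}-\hat u_{\eta\omega}$ satisfies
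$$|\psi(y')-\psi(y)|\gtrsim\hat d_\omega.$$
If $E$ were linear, Lemma \ref{linear}, \eqref{osc} and \eqref{diff} would give $\osc_B\psi\lesssim\lambda^m\hat d_\omega$. The constants do not depend on $m$, so this is impossible for large $m$.
\end{proof}

For a bounded holomorphic function $\psi$ on $\hat U_{\hat v}$ define the seminorm
$$\|\psi\|=\inf_\chi\,\sup_{\hat U_{\hat v}}|\psi-\chi|,$$
where $\chi$ runs through the bounded holomorphic functions on $\hat U_{\hat v}$ which are constant on $F_{\hat v}$. Then $\|\psi\circ g_\omega\|\leq\|\psi\|$. By Cauchy's estimates the Lipschitz constant of $\psi$ on $F_{\hat v}$ is $\lesssim\|\psi\|$.

\begin{lemma}\label{contract}
For every $\delta>0$ there are $m\geq m_0$ and $C_\delta$ with the following property. If $\tau$ is an $m$-type and $\varphi,\psi$ are as in \eqref{phipsi}, then
$$\|\psi\circ g_\omega\|\leq\delta\|\psi\|+C_\delta\osc_{E_v}\varphi$$
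for all paths $\omega$ of positive length starting at $\hat v$.
\end{lemma}

\begin{proof}
We may assume that $\omega$ is an edge. There are finitely many choices of $\omega$ and $B$. We claim that for each of them there is $C_\delta$ such that
$$\|\psi\circ g_\omega\|\leq\tfrac\delta2\|\psi\|+C_\delta\osc_B\psi$$
for all bounded holomorphic $\psi$ on $\hat U_{\hat v}$. Otherwise there are $\psi_j$ with $\sup|\psi_j|\leq2$, $\|\psi_j\circ g_\omega\|\geq\delta/2$ and $\osc_B\psi_j\to0$. By Montel's theorem we may assume that they converge locally uniformly. The limit is constant on $B$, hence on $F_{\hat v}$ by Lemma \ref{unique}. Since $g_\omega(\hat U_{t(\omega)})$ is relatively compact in $\hat U_{\hat v}$, it follows that $\|\psi_j\circ g_\omega\|\to0$. This contradiction proves the claim.

Now use \eqref{osc}. There $\osc_A\psi\lesssim\lambda^m\|\psi\|$, so it suffices to take $m$ large.
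\end{proof}

The next lemma is the central step. If two paths $\theta$ end with the same $w$, their functions $u_\theta$ differ by $O(d_w)$. We want the corresponding functions $\hat u_\eta$ to be equally close, while the edges just before $w$ remain free.

\begin{lemma}\label{key}
Let $E$ be nonlinear and let $\ell$ be as in Lemma \ref{span}. There is a constant $C$ such that for every $q\geq m_0$ we can find a $q$-type $\tau$, a path $w$ with $|w|\geq q$, and, for every path $b$ of length $\ell$ with $t(b)=o(w)$, a pair $(\theta_b,\eta_b)\in X_\tau$, such that $\theta_b$ ends with $bw$ and
$$\|\hat u_{\eta_b}-\hat u_{\eta_{b'}}\|\leq Cd_w\quad\text{for all }b,b'.$$
\end{lemma}

\begin{proof}
Consider the Markov chain on $\cZ$ which moves from $z=(\theta,\eta,h)$ to $z\cdot e$ with probability $\mu_\theta(E_e)/\mu_\theta(E(\theta))$. The maps and the probabilities are continuous and $\cZ$ is compact, so there is a stationary distribution. Let $z_j=(\theta_j,\eta_j,h_j)$, $j\in\mathbb Z$, be the corresponding stationary process. Write
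$$z_{j+1}=z_j\cdot e_j,\qquad\omega_j=\omega(z_j,e_j).$$
By \eqref{step} the pair $(e_j,\omega_j)$ takes a finite number $N_0$ of values, and
\begin{equation}\label{past}
\theta_j=\dots e_{j-2}e_{j-1},\qquad\eta_j=\dots\omega_{j-2}\omega_{j-1}.
\end{equation}

Given $z_0$, the next edges spell a path $w$ starting at $t(\theta_0)$ with probability $\mu_{\theta_0}(E_w)/\mu_{\theta_0}(E(\theta_0))\approx d_w^s$. In particular every vertex occurs with positive probability. By stationarity $\theta_0$ ends with $w$ with probability $\approx d_w^s$. Cut $\theta_0=\dots b_3b_2b_1$ into blocks of length $\ell$. By \eqref{mult} there is $\varepsilon>0$ such that for $k\geq1$,
\begin{equation}\label{prob}
\mathbb P(b_{k+1}=b\mid b_1,\dots,b_k)\geq\varepsilon
\end{equation}
for every \emph{admissible} $b$, that is, every $b$ of length $\ell$ with $t(b)=o(b_k)$.

Choose an integer $K\geq2$ with $K\varepsilon>\ell\log N_0$. Put $\delta=\beta^K$ and take $m$ from Lemma \ref{contract}. None of these depends on $q$. Let $\tau_j$ be the first $m$-type, in a fixed enumeration, with $(\theta_j,\eta_j)\in X_{\tau_j}$, and put $\sigma_j=(e_j,\omega_j,\tau_j)$. The number of $m$-types may be huge. But by \eqref{past} the process $(\sigma_j)$ is a measurable factor of the process $(e_j,\omega_j)$, and entropy does not increase under factors. So the Shannon entropies $H_N=H(\sigma_{-1},\dots,\sigma_{-N})$ satisfy
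\begin{equation}\label{rate}
\lim_{N\to\infty}H_N/N\leq\log N_0.
\end{equation}

Now fix $q$, and let $T$ be the first $q$-type with $(\theta_0,\eta_0)\in X_T$. Put $N(k)=\lceil k\ell/K\rceil$. Let $\cP_k$ be the finite partition of the probability space generated by
$$T,\qquad b_1,\dots,b_k,\qquad\sigma_{-1},\dots,\sigma_{-N(k)}.$$

We claim that for infinitely many $k$ there is an atom of $\cP_k$ on which $b_{k+1}$ takes every admissible value with positive probability. Suppose not. Then for all large $k$ and on every atom, the conditional law of $b_{k+1}$ omits an admissible value. By \eqref{prob} its relative entropy with respect to the law of $b_{k+1}$ given $b_1,\dots,b_k$ is at least $-\log(1-\varepsilon)\geq\varepsilon$. Averaging over the atoms, we get
$$H(b_{k+1}\mid\cP_k)\leq H(b_{k+1}\mid b_1,\dots,b_k)-\varepsilon.$$
Therefore
$$H(\cP_{k+1})-H(\cP_k)\leq H(b_{k+1}\mid b_1,\dots,b_k)-\varepsilon+H_{N(k+1)}-H_{N(k)}.$$
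We sum over $k$ and use $H(\cP_k)\geq H(b_1,\dots,b_k)$. This gives $k\varepsilon\leq H_{N(k)}+O(1)$. By \eqref{rate}, $\varepsilon\leq(\ell/K)\log N_0$, contrary to the choice of $K$. The claim follows.

Take such an atom with $k\geq q$. On it $T$ has a value $\tau$ and $b_k\dots b_1$ has a value $w$. For each admissible $b$ choose a trajectory in the atom with $b_{k+1}=b$, and let $(\theta_b,\eta_b)$ be its pair at time $0$.

It remains to compare two of these trajectories. Let $N=N(k)$. For $0\leq i\leq N$ let $\varphi_i$ and $\psi_i$ be their differences \eqref{phipsi} at time $-i$. At that time both first coordinates end with the path obtained from $w$ by deleting its last $i$ edges. So \eqref{diff} and \eqref{mult} give $\osc\varphi_i\lesssim\beta^{-i}d_w$. For $1\leq i\leq N$ the two trajectories have the same $\omega_{-i}$ and $\tau_{-i}$. Hence $\psi_{i-1}$ and $\psi_i\circ g_{\omega_{-i}}$ differ by a constant, and Lemma \ref{contract} gives
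$$\|\psi_{i-1}\|\leq\delta\|\psi_i\|+C'\beta^{-i}d_w$$
with $C'$ independent of $q$ and $k$. Thus
$$\|\psi_0\|\leq\delta^N\|\psi_N\|+C'd_w\sum_{i\geq1}\delta^{i-1}\beta^{-i}.$$
Here $\|\psi_N\|\lesssim1$ and $\delta^N\leq\beta^{k\ell}\lesssim d_w$. The series converges because $\delta\leq\beta^2$.
\end{proof}

\begin{thm}\label{analytic}
Suppose that \eqref{hyp} holds and that $E$ or $F$ is nonlinear. Then both are nonlinear. Moreover there are a cylinder $B\subset F$ and a real analytic map $G$ of a neighbourhood of $B$ in $\R^p$ into $\R^n$ whose restriction to $B$ is a bilipschitz map onto a clopen subset of $E$.
\end{thm}

\begin{proof}
By Lemma \ref{FE}, $E$ is nonlinear. Apply Lemma \ref{key} and let $q\to\infty$. We suppress $q$ from the notation and pass freely to subsequences. We may assume that $o(w)$, and the vertices $v,\hat v$ and the cylinder $B$ of $\tau$, are fixed. Write $\theta_b=\vartheta_bw$. Fix one block $b_0$, and complete $(\theta_{b_0},\eta_{b_0})$ to a triple in $\cZ$ of type $\tau$. We may assume that these triples converge to $(\theta,\eta,h)\in\cZ$, and that
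$$\vartheta_b\to\bar\vartheta_b,\qquad f_w(x_v)\to x_*,\qquad d_w^{-1}Df_w(x_v)\to S.$$
Here $\bar\vartheta_b$ ends with $b$, the linear map $S$ is invertible, and $B\subset h(E_v)$.

By \eqref{chart}, $d_w^{-1}(f_w-f_w(x_v))\to S\circ\kappa_\theta$ uniformly on $E_v$. In particular $S(\kappa_\theta(E_v))$ lies in the tangent space of $M_{o(w)}$ at $x_*$. Put $\Lambda_b=d(u_{\bar\vartheta_b}-u_{\bar\vartheta_{b_0}})(x_*)$. By \eqref{diff} and Taylor's formula,
$$d_w^{-1}(u_{\theta_b}-u_{\theta_{b_0}})\to\Lambda_b\circ S\circ\kappa_\theta\quad\text{uniformly on }E_v.$$
The functions $d_w^{-1}(\hat u_{\eta_b}-\hat u_{\eta_{b_0}})$ vanish at the base point of $F_{\hat v}$, and their seminorms are bounded by Lemma \ref{key}. So on $F_{\hat v}$ they agree with uniformly bounded holomorphic functions on $\hat U_{\hat v}$. By Montel's theorem we may assume that
$$d_w^{-1}(\hat u_{\eta_b}-\hat u_{\eta_{b_0}})\to\Psi_b\quad\text{uniformly on }F_{\hat v},$$
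with $\Psi_b$ real analytic on $\hat V_{\hat v}$. Apply \eqref{meet} to the pairs $(\theta_{b_0},\eta_{b_0})$ and $(\theta_b,\eta_b)$. The numbers $a/d_w$ are bounded, and we may assume that they converge to some $a_b$.

Let $D=h^{-1}(B)$, a clopen set. Let $x\in D$ be the only preimage of $h(x)$, and let $A$ be the cylinder of level $q$ containing $h(x)$. As the maps of our triples converge uniformly to $h$, the sets $D_A$ shrink to $x$. So \eqref{meet} gives in the limit
\begin{equation}\label{relation}
\Psi_b(h(x))=a_b+\Lambda_b(S\kappa_\theta(x)).
\end{equation}
The points which share their image with another point lie in countably many compact sets $E_{w'}\cap h^{-1}(h(E_{w''}))$ with $E_{w'}\cap E_{w''}=\emptyset$. These are null sets by Lemma \ref{extremal}. Hence \eqref{relation} holds on a dense subset of $D$, and so on $D$.

By Lemma \ref{span} the $\Lambda_b$ span the dual of the tangent space at $x_*$. Thus \eqref{relation} can be solved in the form $\kappa_\theta=\Psi\circ h$ on $D$, with $\Psi:\hat V_{\hat v}\to\R^n$ real analytic. The map $G=\kappa_\theta^{-1}\circ\Psi$ is analytic near $B$, and on $B$ it is the inverse of the Lipschitz map $h:D\to B$.

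Finally, if $F$ were linear, all $\Psi_b$ would vanish on $B$ by Lemma \ref{linear}. Then $\kappa_\theta$ would be constant on $D$, which is impossible.
\end{proof}

\section{Conformal equivalence}

Let $B$ and $G$ be as in Theorem \ref{analytic}. For a path $\omega$ with $F_\omega\subset B$ let $w(\omega)$ be the longest path with $G(F_\omega)\subset E_{w(\omega)}$, and put
$$G_\omega=f_{w(\omega)}^{-1}\circ G\circ g_\omega.$$
The following lemma is an elementary analogue of Levin's finiteness theorem for the symmetries of Julia sets, see \cite{L} and \cite{JX}.

\begin{lemma}\label{finite}
There are only finitely many different maps $G_\omega|F_{t(\omega)}$. Their images are clopen in $E$.
\end{lemma}

\begin{proof}
We have $d_{w(\omega)}\approx\hat d_\omega$, so these maps are uniformly bilipschitz. The set $G(F_\omega)$ is at distance $\gtrsim d_{w(\omega)}$ from the rest of $E$. Hence the images are unions of cylinders of bounded level, and only finitely many images occur. By \eqref{dist}, $G_\omega$ is defined on a neighbourhood of $F_{t(\omega)}$ of fixed size, and its first and second derivatives are uniformly bounded there.

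Suppose that there are infinitely many maps. By the Arzel\`a--Ascoli theorem we find two different ones, $G'$ and $G''$, with the same domain and the same image $D'$, whose difference has arbitrarily small Lipschitz constant. Then $\Theta=G''\circ(G')^{-1}$ maps $D'$ onto itself, and the Lipschitz constant of $\Theta-\mathrm{id}$ is arbitrarily small too.

Fix an integer $J>4/\gamma$, and take $x\in D'$ with $\Delta=\Theta(x)-x\neq0$. If that Lipschitz constant is small enough in terms of $J$, then
$$|\Theta^{j+1}(x)-\Theta^j(x)-\Delta|\leq|\Delta|/2\quad\text{for }0\leq j<J.$$
So the chain $x,\Theta(x),\dots,\Theta^J(x)$ has steps at most $2|\Delta|$ and diameter at least $J|\Delta|/2$. But \eqref{gap}, applied to the smallest cylinder containing the chain, shows that some step is at least $\gamma$ times the diameter. This contradicts the choice of $J$.
\end{proof}

\begin{thm}\label{main}
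Let $E\subset\R^n$ and $F\subset\R^p$ be conformal Cantor sets of the same Hausdorff dimension $s$, at least one of them nonlinear. Then the following are equivalent.
\begin{itemize}
\item[(1)] Some Lipschitz map of a subset of $E$ into $F$ has an image of positive $\Hs$ measure.
\item[(2)] $E$ and $F$ have Lipschitz equivalent subsets of positive $\Hs$ measure.
\item[(3)] $E$ and $F$ are Lipschitz equivalent.
\item[(4)] There are non-empty clopen sets $E'\subset E$ and $F'\subset F$, and injective conformal maps $\kappa$ and $\hat\kappa$ defined near them, such that $\kappa(E')$ and $\hat\kappa(F')$ are isometric.
\end{itemize}
For $n=p$, condition {\rm(4)} says that an injective conformal map takes a non-empty clopen subset of $F$ onto a clopen subset of $E$.

If these conditions hold, both sets are nonlinear. Furthermore there are loops $w$ and $\omega$ and a similarity $S$ such that, with $\theta=\dots ww$ and $\eta=\dots\omega\omega$, the map $\Phi=\kappa_\theta^{-1}\circ S\circ\hat\kappa_\eta$ takes $F(\eta)$ onto a clopen subset of $E(\theta)$ and
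\begin{equation}\label{conj}
\Phi\circ g_\omega=f_w\circ\Phi\quad\text{on }F(\eta).
\end{equation}
Here $S$ is defined on $\hat\kappa_\eta(F(\eta))$ and multiplies all distances by one positive factor.
\end{thm}

\begin{proof}
By Lemma \ref{clopen}, (4) implies (3). Clearly (3) implies (2) and (2) implies (1). The existence of $\Phi$ implies (4). So assume (1). By Theorem \ref{analytic} both sets are nonlinear and we have the map $G$ on a cylinder $B\subset F_{\hat v}$.

We first show that for every $y\in B$ the restriction of $DG(y)$ to $T_y\hat M_{\hat v}$ is a multiple of an isometry. If not, then for some $k$ with $0<k<\dim\hat M_{\hat v}$ the $k$ largest eigenvalues of the quadratic form $|DG(y)\xi|^2$ on this space are strictly larger than the others. Near $y$ their eigenspaces span an analytic subbundle $\cV$ of rank $k$. Let $F_\omega$ lie in a small cylinder containing $y$. Since $f_{w(\omega)}$ and $g_\omega$ are conformal, $g_\omega^*\cV$ is obtained from $G_\omega$ by the same rule. By Lemma \ref{unique} the germ of $G_\omega|\hat M_{t(\omega)}$ along $F_{t(\omega)}$ is determined by $G_\omega|F_{t(\omega)}$. So by Lemma \ref{finite} the bundles $g_\omega^*\cV$ have finitely many germs. This contradicts Lemma \ref{split} for $F$. The multiple is not zero, as $G$ is bilipschitz on $B$.

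Follow the address of a point of $B$. By Lemma \ref{finite} it has initial parts $\omega_1$ and $\omega_1\omega$, with $|\omega|>0$, which give the same map $\Phi=G_{\omega_1}$ on $F_{t(\omega_1)}$. Write $w(\omega_1\omega)=w(\omega_1)w$. Then $\omega$ and $w$ are loops and \eqref{conj} holds. Also $|w|>0$, because $\Phi$ is injective.

Let $y$ and $y'$ be distinct points of $F(\eta)$. Their images under $g_\omega^j$ tend to the fixed point $y_*$ of $g_\omega$, and they stay in $\hat M_{t(\omega)}$. On the tangent space at $y_*$ the derivative of $G_{\omega_1}$ is a positive multiple of an isometry. Hence
$$\frac{|f_w^j(\Phi(y))-f_w^j(\Phi(y'))|}{|g_\omega^j(y)-g_\omega^j(y')|}=\frac{|\Phi(g_\omega^j(y))-\Phi(g_\omega^j(y'))|}{|g_\omega^j(y)-g_\omega^j(y')|}$$
tends to a positive limit independent of $y$ and $y'$. By \eqref{chart} the quotient
$$|\kappa_\theta(\Phi(y))-\kappa_\theta(\Phi(y'))|\,/\,|\hat\kappa_\eta(y)-\hat\kappa_\eta(y')|$$
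is therefore independent of $y$ and $y'$. So $S=\kappa_\theta\circ\Phi\circ\hat\kappa_\eta^{-1}$ is a similarity.
\end{proof}

\begin{rem}
Nonlinearity cannot be dropped. For self-similar sets (1) does not imply (3), see \cite{G}. Nor does (3) imply (4). Three homotheties of the plane with ratio $1/4$ give Lipschitz equivalent sets whether their centres are equally spaced on a line or form an equilateral triangle. Only the first of these sets has pieces lying on analytic curves.

Note also that the theorem does not say that the given Lipschitz map is conformal. The map $\Phi$ is a new one.
\end{rem}

\section{Schottky groups and Julia sets}

In this section $n=p=2$ and we identify $\R^2$ with $\C$. The limit charts are then holomorphic, with $\kappa_\theta(x_v)=0$ and $\kappa_\theta'(x_v)=1$.

\begin{lemma}\label{plane}
If $E\subset\C$ is linear and $t(\theta)=t(\vartheta)=v$, then $\kappa_\theta=\kappa_\vartheta$.
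\end{lemma}

\begin{proof}
By Lemma \ref{linear}, $|\kappa_\theta'/\kappa_\vartheta'|=1$ on $M_v$. This is enough if $M_v$ is open. If the manifolds are curves, \eqref{chart} shows that $\kappa_\theta(E_v)$ lies on a line. By Lemma \ref{unique} so does $\kappa_\theta(M_v)$, and likewise $\kappa_\vartheta(M_v)$. Hence the argument of $\kappa_\theta'/\kappa_\vartheta'$ is constant on $M_v$ too. So this quotient is identically $1$.
\end{proof}

Two groups of M\"obius maps are \emph{commensurable} if their intersection has finite index in both. Limit sets carry the spherical metric.

\begin{thm}\label{schottky}
Let $\Gamma,\hat\Gamma\subset\mathrm{PSL}_2(\C)$ be Schottky groups of rank at least two. Their limit sets $E$ and $F$ are Lipschitz equivalent if and only if $\Gamma$ is commensurable with a conjugate of $\hat\Gamma$ by a M\"obius or anti-M\"obius map.
\end{thm}

\begin{proof}
Commensurable groups have the same limit set, so the condition is sufficient.

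For the converse we may assume that $\infty\notin E\cup F$. The usual coding by reduced words, read in long blocks, makes $E$ a conformal Cantor set whose maps belong to $\Gamma$, see \cite{B}. Its limit charts are M\"obius maps. If $w$ is a loop, the chart of $\dots ww$ conjugates $f_w$ to a similarity, by \eqref{sim}. So its pole is the repelling fixed point of $f_w$. Take two loops at one vertex with disjoint cylinders. Their maps have different attracting fixed points and hence, $\Gamma$ being discrete, different repelling ones. By Lemma \ref{plane}, $E$ is nonlinear.

The map $\Phi$ of Theorem \ref{main} is the restriction of a M\"obius or anti-M\"obius map. Conjugate $\hat\Gamma$ by it. By \eqref{conj} the two groups now share the element $f_w$. The two limit sets coincide near its attracting fixed point. Applying the powers of $f_w^{-1}$ we get $E=F$.

The stabilizer of $E$ in $\mathrm{PSL}_2(\C)$ is a closed subgroup. Its identity component fixes every point of the Cantor set $E$ and is trivial. So the stabilizer is discrete. Both $\Gamma$ and $\hat\Gamma$ act cocompactly on the hyperbolic convex hull of $E$. Hence both have finite index in the stabilizer.
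\end{proof}

The passage from local conformal maps between Julia sets to global ones is studied in general in \cite{DFG} and \cite{JX}. In the next theorem a direct argument is short.

\begin{thm}\label{julia}
Let $c$ and $\hat c$ lie outside the Mandelbrot set. The Julia sets $E$ of $P(z)=z^2+c$ and $F$ of $\hat P(z)=z^2+\hat c$ are Lipschitz equivalent if and only if $\hat c=c$ or $\hat c=\bar c$.
\end{thm}

\begin{proof}
The condition is clearly sufficient. Let $\cG$ be the Green function of $\C\setminus E$ with pole at infinity, scaled so that $\cG(0)=1$. We recall the standard facts about it. It is continuous and even, it vanishes exactly on $E$, and $\cG\circ P=2\cG$. Its critical points off $E$ are $0$ and the iterated preimages of $0$, and $0$ is a non-degenerate saddle. For $t>1$ the set $\{\cG<t\}$ is a Jordan domain. On $V=\{\cG<2\}$ the polynomial $P$ has two univalent inverse branches $f_+$ and $f_-=-f_+$. The images of $V$ under their compositions of length $i$ are the components of $\{\cG<2^{1-i}\}$. For large $i$ these compositions generate $E$ as a conformal Cantor set. Let $\hat\cG$, $\hat V$ and $g_\pm$ be the same objects for $\hat P$.

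We check that $E$ is nonlinear. Let $k:V\to\C$ be the Koenigs map of $f_+$. It is univalent, and $k\circ f_+=A_+\circ k$ with $A_+$ affine. On each $V_v$ the maps $k$ and $k\circ f_-$ agree, up to affine maps, with the limit charts of the sequences $(\dots,+,+)$ and $(\dots,+,-)$. If $E$ were linear, Lemma \ref{plane} would give $k\circ f_-=A_-\circ k$ with $A_-$ affine. Then $k(-z)=A(k(z))$ with $A=A_-\circ A_+^{-1}$, first on $f_+(V)$ and then on $V$. So $A$ is a non-trivial involution and $A_-'=-A_+'$. The multipliers $1/A_\pm'$ of the two fixed points of $P$ would add up to $0$. But these points are the roots of $z^2-z+c$, so their multipliers add up to $2$.

Now let $E$ and $F$ be Lipschitz equivalent, and take $\Phi$, $f=f_w$ and $g=g_\omega$ from Theorem \ref{main}. Replacing $\hat c$ by its conjugate if necessary, we may assume that $\Phi$ is holomorphic. Near the fixed point of $g$ it is univalent, it maps exactly the points of $F$ to $E$, and $\Phi\circ g=f\circ\Phi$. Let $f$ and $g$ be branches of $P^{-a}$ and $\hat P^{-b}$.

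The Jordan domains $D_j=g^j(\{\hat\cG<3/2\})$ shrink to the fixed point, their boundaries miss $F$, and $\overline{D_{j+1}}\subset D_j$. Fix a large $j$. By the maximum principle the values of $Q=(\cG\circ\Phi)/\hat\cG$ on $\overline{D_j}\setminus F$ lie between its minimum and its maximum $t$ on $\partial D_j$, and both are positive. Since $Q\circ g=2^{b-a}Q$, this forces $a=b$. Hence $Q$ takes the value $t$ also on $\partial D_{j+1}$. The non-negative harmonic function $t\hat\cG-\cG\circ\Phi$ thus has a zero in the connected open set $D_j\setminus F$. So $\cG\circ\Phi=t\hat\cG$ on $D_j$.

Comparing critical values, we see that $t$ is a power of $2$. Therefore $\Phi$ maps a small component of some $\{\hat\cG<2^{-i}\}$ onto a component of some $\{\cG<2^{-i'}\}$. Composing with the corresponding branches, we obtain a biholomorphic map $H:\hat V\to V$ with $\cG\circ H=\hat\cG$.

Two such maps differ by an automorphism of $V$ which preserves $\cG$. This automorphism fixes the saddle $0$, and its derivative there is $\pm1$. By the Schwarz lemma it is $\pm\mathrm{id}$. So $\pm H$ are the only such maps. One of them is $z\mapsto H(-z)$, whence $H$ is odd. Another one is $P\circ H\circ g_+$. Changing the sign of $H$ if necessary, we get $P\circ H=H\circ\hat P$ on $g_+(\hat V)$, and by oddness on all of $\{\hat\cG<1\}$.

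As $H$ is odd, the formula $H(\hat P(z))=P(H(z))$ extends it to a biholomorphic map of $\{\hat\cG<4\}$ onto $\{\cG<4\}$. The extension is again odd. Repeating this we obtain an odd automorphism $z\mapsto\zeta z$ of $\C$ with $\zeta^2z^2+c=\zeta(z^2+\hat c)$. So $\zeta=1$ and $\hat c=c$.
\end{proof}

\begin{rem}
When the dimensions agree, Theorem \ref{main} shows that in Theorems \ref{schottky} and \ref{julia} it is enough to assume that $F$ is a Lipschitz image of $E$.

The argument with the poles also applies to the set of numbers whose continued fraction digits lie in a given finite set with at least two elements. There the repelling fixed points are the Galois conjugates of the attracting ones. So such a set is nonlinear. There is no Lipschitz surjection, in either direction, between it and a strongly separated self-similar set of the same dimension.
\end{rem}

\begin{rem}
When both sets are linear, the differences $u_\theta-u_\vartheta$ vanish on them and our method gives nothing. That case contains the problem of Falconer and Marsh for self-similar sets, which we do not address.

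We do not know how much smoothness can replace analyticity on the line, where \cite{LM} allows maps with H\"older continuous derivatives. Some form of disconnectedness is needed in Theorem \ref{main}, by \cite{FM1}. Does the theorem hold for totally disconnected sets which satisfy only the open set condition?
\end{rem}

\end{document}
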